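\documentclass[a4paper,11pt]{article}

\usepackage[english]{babel}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{thm*}{Theorem}

\newcommand{\bbZ}{\mathbb{Z}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}
\sloppy

\title{Random groups do not act on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Let $F$ be the free group on $m \geq 2$ generators, and let $0<d<1/2$. A \emph{random group at density $d$} is a quotient $\Gamma$ of $F$ by $\lfloor (2m-1)^{d\ell} \rfloor$ relators, drawn independently and uniformly among the cyclically reduced words of length $\ell$. A property holds \emph{with high probability} if its probability tends to $1$ as $\ell \to \infty$. For instance, $\Gamma$ is with high probability infinite, torsion-free and hyperbolic (see~\cite{Ollivier}). When $\ell$ is even, $\Gamma$ acts on the plane by sending every generator to the same involution. Gromov conjectured that random groups have no interesting smooth action on compact manifolds (see~\cite{FisherSilberman}). We prove this for surfaces, in a range of densities, and without assuming any smoothness.

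\begin{thm*}
Let $1/3<d<1/2$. Let $S$ be a compact connected surface, or a connected open subset of the sphere. If $S$ is the torus or the Klein bottle, assume moreover that $d \geq 0.4999$. Then, with high probability, the image of every homomorphism $\Gamma \to \mathrm{Homeo}(S)$ has at most two elements.
\end{thm*}

The surface may have boundary and need not be orientable. In particular the theorem applies, for every $d>1/3$, to the plane, the disk and the sphere.

Let us recall what was known. Orlef~\cite{Orlef} proved that random groups have no non-trivial orientation-preserving action on the line. Kozma and Lubotzky~\cite{KozmaLubotzky} excluded linear representations of any given degree. The closest work in higher dimension is that of Fisher and Silberman~\cite{FisherSilberman}. They exclude smooth volume-preserving actions for a model of infinitely presented random groups. In the density model with $d>1/3$, they show that such actions have discrete spectrum. Their argument uses a strengthening of property~(T), which holds in this range~\cite{Zuk,Kotowski}; see~\cite{Zimmer26} for recent work on actions of groups with property~(T). It needs both a derivative and an invariant volume, and we have neither. I know of no earlier result that excludes actions of random groups by homeomorphisms on a surface.

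The theorem does not cover the whole conjecture in dimension two. The proof says nothing for $d \leq 1/3$, and I have not been able to remove the extra hypothesis for the torus and the Klein bottle. Also, $S$ is fixed before $\ell$ tends to infinity. Since every finite group acts faithfully on some closed surface, a statement uniform in $S$ would rule out all finite quotients of $\Gamma$ of order greater than two.

\subsection*{Sketch of the proof}

The starting point is Le Roux's proof that $\bbZ^2$ does not act minimally on the plane~\cite{LeRoux}. He attaches to a disk $K$ its \emph{return-time set}, made of the group elements $g$ such that $gK$ meets $K$. Plane topology restricts this set, because it describes the intersection pattern of the translates of $K$. He then produces a disk that violates the restriction.

We follow this plan with a curve $K$. The role played in~\cite{LeRoux} by Franks's lemma is taken here by two theorems on intersection graphs. Consider the curves $uK$, where $u$ runs through a large ball of $F$, and suppose that the proportion of intersecting pairs is small but not negligible. Then there are large sets of words $A,B,A',B'$ such that all of $A^{-1}B$, and none of $A'^{-1}B'$, consists of return times. There are so many relators that one of them identifies an element of the first set with an element of the second, which is absurd. Thus the proportion of intersecting pairs avoids some interval. But if the action is not trivial, we can let $K$ grow continuously from a point, and the proportion has to cross this interval.

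\section{Background material}

\subsection*{Intersection graphs of curves}

A \emph{curve} in a surface is a continuous image of $[0,1]$. The \emph{intersection graph} of a finite family of curves has one vertex for each member of the family, and an edge for each pair of members that meet. The same graph can be realised by simple polygonal arcs. To see this, thicken the curves to connected open sets with the same intersection pattern, mark a point in each pairwise intersection, and draw in each open set an arc through its marked points. Intersection graphs of curves in the plane, or equivalently in the sphere, are called \emph{string graphs}. A disjoint union of string graphs is a string graph.

\begin{thm*}[Fox--Pach, \cite{FoxPach}]
For every $\beta>0$ there is $\delta>0$ such that every string graph with $n \geq 2$ vertices and at least $\beta n^2$ edges contains a complete bipartite subgraph with both parts of size at least $\delta n/\log n$.
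\end{thm*}

\begin{thm*}[Chudnovsky--Scott--Seymour--Spirkl, \cite{CSSS}]
For every graph $H$ there is $\epsilon_0 \in (0,1)$ with the following property. If a graph with $n\geq 2$ vertices contains no subdivision of $H$ as an induced subgraph, then it has either a vertex of degree at least $\epsilon_0 n$, or two disjoint sets of at least $\epsilon_0 n$ vertices with no edge between them.
\end{thm*}

From now on, $H$ is the graph obtained from the complete graph $K_8$ by subdividing each edge once. We put $\alpha=\epsilon_0/33$. The next observation goes back to Sinden~\cite{Sinden}.

\begin{lemma}\label{lem.sinden}
An intersection graph of curves in a disjoint union of spheres and tori contains no subdivision of $H$ as an induced subgraph.
\end{lemma}

\begin{proof}
Suppose it does, and realise it by simple polygonal arcs. The eight branch vertices give disjoint arcs $J_1,\dots,J_8$. For $i<j$, the inner vertices of the subdivided edge $ij$ give a connected set that meets $J_i$ and $J_j$ and no other $J_k$. These $28$ sets are pairwise disjoint. In each of them, choose an arc from $J_i$ to $J_j$ whose interior avoids both. Contracting each $J_i$ to a point, we obtain an embedding of $K_8$ in the sphere or the torus. But by Euler's formula, a simple graph with $8$ vertices embedded in one of these surfaces has at most $24$ edges.
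\end{proof}

\begin{lemma}\label{lem.sparse}
In such an intersection graph, let $X$ and $Y$ be disjoint sets of $n\geq 8$ vertices each, such that $X\cup Y$ spans at most $\alpha n^2$ edges. Then there are $A\subset X$ and $B\subset Y$, of size at least $\alpha n$, with no edge between them.
\end{lemma}

\begin{proof}
Take a maximal matching between $X$ and $Y$. If it has fewer than $n/2$ edges, the unmatched vertices provide $A$ and $B$.

Otherwise, replace each matched pair of curves by its union, which is again a curve. We get an intersection graph with at least $n/2$ vertices and at most $\alpha n^2$ edges. Delete the vertices of degree greater than $8\alpha n$; there are fewer than $n/4$ of them. We are left with $n'\geq n/4$ vertices, all of degree at most $32\alpha n'<\epsilon_0 n'$. By Lemma~\ref{lem.sinden} and the theorem of~\cite{CSSS}, there are two disjoint sets of at least $\epsilon_0 n'\geq\alpha n$ matched pairs with no edge between them. Let $A$ consist of the $X$-ends of the pairs in the first set, and $B$ of the $Y$-ends of the pairs in the second.
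\end{proof}

\subsection*{Random relators}

Put $b=2m-1$, and let $M=\lfloor b^{d\ell}\rfloor$ be the number of relators. We fix the constants
$$
\gamma=\min\Big(1-2d,\ \frac{3d-1}{4}\Big),\qquad \lambda=\frac{1-d+\gamma}{2},\qquad \eta=\frac{d-\lambda}{3}.
$$
Since $1/3<d<1/2$, they are positive, and $\lambda<d-\gamma$. We also set
$$
h_0=\Big\lfloor \frac{(d-\gamma/2)\ell}{2}\Big\rfloor,\qquad h=\lfloor\lambda\ell\rfloor,\qquad \theta=b^{-(1-2d+2\gamma)\ell}.
$$
Throughout the paper $\ell$ is large enough in terms of $m$ and $d$. In particular
\begin{equation}\label{eq.range}
(d-\gamma)\ell\ \leq\ \ell-2h\ \leq\ 2h_0-4\sqrt{\ell}, \qquad 4h_0\leq \ell\leq 4h.
\end{equation}

A \emph{letter} is a generator of $F$ or its inverse, and elements of $F$ are identified with reduced words. Let $V_r$ be the set of words of length at most $r$. For $L\geq3$, let $W_L(x,y)$ be the set of words of length $L$ with first letter $x$ and last letter $y$. We have
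$$
b^r\leq |V_r|\leq 2b^r,\qquad b^{L-3}\leq|W_L(x,y)|\leq b^{L},
$$
and the number of cyclically reduced words of length $\ell$ lies between $b^\ell/2$ and $2b^\ell$.

A \emph{block} of length $L \leq \ell$ is a subset $P$ of some $W_L(x,y)$. Its \emph{weight} is $\omega(P)=|P|b^{-L}$. It is \emph{simple} if one of the following holds:
\begin{itemize}
\item $P=A^{-1}B$ for some $A,B\subset V_h$, the product being taken in $F$;
\item $P$ or $W_L(x,y)\setminus P$ has at most $b^h$ elements.
\end{itemize}
The number of simple blocks is $\exp(O(\ell b^h))$. Two blocks $P\subset W_L(x,y)$ and $Q\subset W_{\ell-L}(x',y')$ are \emph{complementary} if $x'\neq y^{-1}$ and $y'\neq x^{-1}$. In this case $PQ$ consists of $|P||Q|$ cyclically reduced words of length $\ell$.

The following lemma is our only use of the randomness of $\Gamma$. Cutting the relators into a few long factors is the idea behind~\cite{Zuk,Kotowski}, and union bounds of a similar kind appear in~\cite{Orlef,KozmaLubotzky}. Relators are counted with multiplicity.

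\begin{lemma}\label{lem.relators}
With high probability, the following two properties hold.
\begin{itemize}
\item[\rm(R1)] If $P,Q$ are complementary simple blocks and $N=M\omega(P)\omega(Q)$ is at least $\ell^2b^h$, then $PQ$ contains at least $N/4$ relators.
\item[\rm(R2)] Every word of length $L$, $1 \leq L\leq\ell$, is a prefix of at most $\ell^2\max(1,Mb^{-L})$ relators.
\end{itemize}
\end{lemma}

\begin{proof}
The number of relators in $PQ$ is binomial, with mean at least $N/2$. By Chernoff's bound, it is less than $N/4$ with probability at most $e^{-N/16}\leq \exp(-\ell^2b^h/16)$. There are only $\exp(O(\ell b^h))$ pairs $(P,Q)$, and (R1) follows.

The number of relators with a given prefix of length $L$ is binomial, with mean $\mu\leq 2Mb^{-L}$. It exceeds a number $t\geq 6\mu$ with probability at most $2^{-t}$. So (R2) fails with probability at most $2b^\ell\, 2^{-\ell^2}$.
\end{proof}

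For the rest of the paper we fix a presentation that satisfies (R1) and (R2). We denote by $\Gamma^+$ the image in $\Gamma$ of the words of even length. It is a normal subgroup of index at most two.

\subsection*{Return-time sets}

In this subsection $\Gamma$ acts on an arbitrary set, and $F$ acts through $\Gamma$. Following~\cite{LeRoux}, we define the \emph{return-time set} of a subset $K$ as
$$
R(K)=\{g\in F,\ gK\cap K\neq\emptyset\}.
$$
Thus $uK$ meets $vK$ if and only if $u^{-1}v\in R(K)$. The set $R(K)$ is symmetric. Hence, if $pq$ is a relator, then $p\in R(K)$ if and only if $q\in R(K)$.

We say that $K$ is \emph{loose} if, for all $L\in[2h_0,2h]$ and all letters $x,y$, the set $W_L(x,y)\setminus R(K)$ contains a simple block of weight at least $1/\ell$.

\begin{lemma}\label{lem.extend}
If $K$ is loose, then such blocks exist for all $L\in[\ell-2h,2h]$.
\end{lemma}

\begin{proof}
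Let $\ell-2h\leq L<2h_0$. Suppose that $W_L(x,y)\cap R(K)$ contains a set $Q$ of exactly $b^h$ words. By~\eqref{eq.range} we have $\ell-L\in[2h_0,2h]$. So there is a simple block $P$, complementary to $Q$ and disjoint from $R(K)$, with $\omega(P)\geq1/\ell$. Since $Mb^{-L}\geq b^{\gamma\ell/2}/2$, we have $M\omega(P)\omega(Q)\geq\ell^2b^h$. Then (R1) gives a relator $pq$ with $p\notin R(K)$ and $q\in R(K)$, which is impossible.

Therefore the block $W_L(x,y)\setminus R(K)$ is itself simple. Its weight is at least $b^{-3}-b^{h-L}$. This exceeds $1/\ell$, because $L\geq(d-\gamma)\ell$ and $\lambda<d-\gamma$.
\end{proof}

We need to control the cancellations in the words $u^{-1}v$. Let $r\in[h_0,h]$ and $1\leq D\leq\sqrt\ell$ be integers. A \emph{$D$-cell} of $V_r$ consists of all the words in $V_r$ with a given length greater than $r-D$, a given prefix of length $D$, and a given last letter. Two $D$-cells are \emph{apart} if their prefixes are distinct. There are at most $4mDb^D$ cells. At most $2b^{r-D}$ words of $V_r$ belong to no cell, and at most $2b^{r-D}$ have any given prefix of length $D$.

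\begin{lemma}\label{lem.key}
Let $K$ be loose. Let $A,B$ be subsets of two $D$-cells of $V_r$ that are apart, with $|A|,|B|\geq b^{r-\eta\ell}$. Then $uK\cap vK=\emptyset$ for at least $\theta|A||B|$ pairs $(u,v)\in A\times B$.
\end{lemma}

\begin{proof}
All the pairs $(u,v)\in A\times B$ have the same longest common prefix, of length less than $D$. So $(u,v)\mapsto u^{-1}v$ is a bijection from $A \times B$ onto a simple block $P$, whose length $L$ lies in $[2r-4D,2r]$. We have $\omega(P)\geq b^{-2\eta\ell}$.

By~\eqref{eq.range}, both $L$ and $\ell-L$ belong to $[\ell-2h,2h]$. Lemma~\ref{lem.extend} provides a simple block $Q$, complementary to $P$ and disjoint from $R(K)$, with $\omega(Q)\geq1/\ell$. Since $d-2\eta>\lambda$, property (R1) applies. It gives at least $Mb^{-L}|P|/(4\ell)$ relators $pq\in PQ$, and for each of them $p\notin R(K)$. By (R2),
$$
|P\setminus R(K)|\ \geq\ \frac{\min(1,Mb^{-L})}{4\ell^3}\,|P|.
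$$
Finally $Mb^{-L}\geq Mb^{-2h}\geq b^{-(1-2d+\gamma)\ell}/2$, so the right-hand side is at least $\theta|P|$.
\end{proof}

\begin{corollary}\label{cor.complete}
Let $K$ be loose and $r\in[h_0,h]$. Let $A,B\subset V_r$ be two sets, possibly equal, of size at least $|V_r|/\ell^2$. Then $uK\cap vK=\emptyset$ for some $u\in A$ and $v\in B$.
\end{corollary}

\begin{proof}
Take $D=\lceil3\log_b\ell\rceil$. Then there are at most $\ell^4$ cells, and $2b^{r-D}\leq2|V_r|/\ell^3$. At least half of $A$ lies in cells, so some cell contains at least $|V_r|/(2\ell^6)$ elements of $A$. At least half of $B$ lies in cells that are apart from this one, so one of them contains at least $|V_r|/(2\ell^6)$ elements of $B$. Apply Lemma~\ref{lem.key}.
\end{proof}

Here is how we will check that a set $K$ is loose. Fix two distinct letters $a,a'$. Given $L\in[2h_0,2h]$ and letters $x,y$, put
\begin{equation}\label{eq.XY}
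r=\lceil L/2\rceil\in[h_0,h],\qquad X=W_r(a,x^{-1}),\qquad Y=W_{L-r}(a',y).
\end{equation}
The sets $X,Y$ are disjoint subsets of $V_r$ with at least $b^{r-4}$ elements each. For $A\subset X$ and $B\subset Y$, the set $A^{-1}B$ is a simple block in $W_L(x,y)$, of weight at least $|A||B|b^{-2r}$. So it suffices to find $A$ and $B$ of size at least $c\,b^r$, with $c>0$ depending only on $m$, such that $uK\cap vK=\emptyset$ for all $(u,v)\in A\times B$.

\begin{lemma}\label{lem.point}
If a point $z$ is not fixed by $\Gamma^+$, then $\{z\}$ is loose.
\end{lemma}

\begin{proof}
Let $r,X,Y$ be as in~\eqref{eq.XY}. We claim that, for every point $z'$, at least $b^{r-7}$ words $u\in X$ satisfy $uz\neq z'$.

Suppose this fails for some $z'$. Let $p,p'$ be two words of the same length $k\in\{2,3\}$ that begin with $a$. Choose a letter $t$ such that $pt$ and $p't$ are reduced. The set $W_{r-k}(t,x^{-1})$ has at least $b^{r-6}>2b^{r-7}$ elements, so it contains a word $w$ with $pwz=p'wz=z'$. Hence $p^{-1}z'=p'^{-1}z'$.

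For $k=2$, this says that the point $z''=(as)^{-1}z'$ does not depend on the letter $s\neq a^{-1}$. Every letter $t$ is the last letter of some reduced word $ast$. So the case $k=3$ says that $t^{-1}z''$ does not depend on the letter $t$. Thus $z''$ is fixed by all the words of length two, hence by $\Gamma^+$. Since $\Gamma^+$ is normal and $z''$ is in the orbit of $z$, the point $z$ is fixed by $\Gamma^+$. This contradiction proves the claim.

We can now split $X$ into two sets $X_1,X_2$, of size at least $b^{r-7}/2$, with $X_1z\cap X_2z=\emptyset$. Indeed, if some fibre of the map $u\mapsto uz$ has at least this size, take it as $X_1$. Otherwise, add fibres to $X_1$ one at a time until it reaches this size. For some $i \in \{1,2\}$, at least half of the words $v\in Y$ satisfy $vz\notin X_iz$. Take $A=X_i$, and let $B$ be the set of these words.
\end{proof}

\begin{corollary}\label{cor.fibres}
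If $z$ is not fixed by $\Gamma^+$ and $r\in[h_0,h]$, then every fibre of the map $u\mapsto uz$ on $V_r$ has fewer than $|V_r|/\ell^2$ elements. In particular, $\Gamma^+$ has no proper subgroup of index at most $\ell^2/2$.
\end{corollary}

\begin{proof}
For the first assertion, apply Corollary~\ref{cor.complete} to $K=\{z\}$, with $A=B$ a fibre. It follows that the orbit of $z$ has more than $\ell^2$ points. For the second assertion, let $\Gamma$ act on the cosets of the subgroup.
\end{proof}

\subsection*{Homeomorphisms of surfaces}

We will use two more known results.

\begin{thm*}[Brown--Kister, \cite{BrownKister}]
An orientation-preserving homeomorphism of a connected oriented surface without boundary preserves each component of the complement of its fixed point set.
\end{thm*}

\begin{thm*}[Paris, \cite{Paris}]
Let $\pi$ be a finitely generated free group, or the fundamental group of a closed orientable surface, and let $p$ be a prime. Then the kernel of the action of $\mathrm{Out}(\pi)$ on $H_1(\pi,\bbZ/p\bbZ)$ is residually a finite $p$-group.
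\end{thm*}

\section{The planar case}

We prove a little more than the theorem: every action of $\Gamma^+$ on $S$ is trivial.

\begin{proof}[Proof of the theorem in the planar case]
Let $S$ be a connected open subset of the sphere, possibly the whole sphere. Suppose that $\Gamma^+$ acts non-trivially on $S$. By Corollary~\ref{cor.fibres}, the action preserves the orientation. Consider the induced action of $\Gamma$ on $\Gamma\times_{\Gamma^+}S$. This space is a disjoint union of one or two copies of $S$, and one of them carries the given action of $\Gamma^+$. For a curve $K\subset S$, put
$$
\Phi(K)=\max_{h_0\leq r\leq h}\ \frac{|\{(u,v)\in V_r \times V_r,\ uK\cap vK\neq\emptyset\}|}{|V_r|^2}.
$$
Let $\epsilon=\alpha/(4b^8)$. The next lemma shows that there is a gap in the values of $\Phi$.

\begin{lemma}\label{lem.gap}
Let $K$ be a curve with $\Phi(K)\leq\epsilon$. Then
\begin{itemize}
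\item[\rm(i)] $K$ is loose;
\item[\rm(ii)] $\Phi(K)\leq\epsilon/2$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of the lemma]
Let $r,X,Y$ be as in~\eqref{eq.XY}, and keep only $n=b^{r-4}$ words in each of $X$ and $Y$. The intersection graph of the corresponding curves $uK$ has at most $\epsilon|V_r|^2\leq\alpha n^2$ edges. Lemma~\ref{lem.sparse} provides sets $A \subset X$ and $B \subset Y$, of size at least $\alpha b^{r-4}$, with no edge between them. This proves (i).

If (ii) fails, then for some $r\in[h_0,h]$ the string graph of the family $(uK)_{u\in V_r}$ has at least $\epsilon|V_r|^2/5$ edges. By the Fox--Pach theorem, it contains a complete bipartite subgraph with parts of size at least $\delta|V_r|/\log|V_r|\geq|V_r|/\ell^2$. Since $K$ is loose, this contradicts Corollary~\ref{cor.complete}.
\end{proof}

Let $z_0\in S$ be a point that is not fixed by $\Gamma^+$. Let $U$ be the component of $z_0$ in the open set of such points. Then $U$ contains $gz_0$ for every $g\in\Gamma^+$. Indeed, if $gz_0\neq z_0$, then by the Brown--Kister theorem these two points lie in the same component of $S\setminus\mathrm{Fix}(g)$, and that component is contained in $U$.

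Hence there is a path $c:[0,1]\to U$ that starts at $z_0$ and visits $gz_0$ for every word $g\in V_{2h}$ of even length. Put $K_t=c([0,t])$. By Corollary~\ref{cor.fibres} we have $\Phi(K_0)\leq\ell^{-2}<\epsilon$. On the other hand, $uK_1$ meets $vK_1$ whenever the lengths of $u,v\in V_h$ have the same parity. So $\Phi(K_1)\geq1/2>\epsilon$.

For each pair $(u,v)$, the set of times $t$ such that $uK_t$ meets $vK_t$ is either empty or a closed interval ending at $1$. Thus there is a first time $\tau>0$ such that $\Phi(K_\tau)>\epsilon$. Let $z=c(\tau)$. The curve $K_\tau$ is the union of $\{z\}$ and of the curves $K_s$ with $s<\tau$. Since $V_h$ is finite, we can choose a single $s<\tau$ such that every pair $u,v\in V_h$ with $uK_\tau\cap vK_\tau\neq\emptyset$ satisfies one of the four conditions
$$
uK_s\cap vK_s\neq\emptyset,\qquad uz\in vK_s,\qquad vz\in uK_s,\qquad uz=vz.
$$

Fix $r\in[h_0,h]$. We bound the proportion of pairs in $V_r\times V_r$ that satisfy each condition. Since $s<\tau$, Lemma~\ref{lem.gap} applies to $K_s$. So $K_s$ is loose, and the first proportion is at most $\epsilon/2$.

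For a given $u$, the curves $vK_s$ that contain the point $uz$ all meet each other. By Corollary~\ref{cor.complete}, there are fewer than $|V_r|/\ell^2$ such words $v$. So the second proportion is at most $\ell^{-2}$, and by symmetry so is the third.

The point $z$ belongs to $U$, so the fourth proportion is at most $\ell^{-2}$ by Corollary~\ref{cor.fibres}. Altogether
$$
\Phi(K_\tau)\leq\epsilon/2+3\ell^{-2}<\epsilon,
$$
which contradicts the definition of $\tau$.
\end{proof}

\section{The non-planar case}

We begin with the torus. In the previous section, planarity was used only in the proof of Lemma~\ref{lem.gap}\,(ii), through the Fox--Pach theorem. When $d$ is close to $1/2$, the disjoint pairs given by Lemma~\ref{lem.key} are numerous enough to do without it. The argument combines two standard tools: dependent random choice (see~\cite{FoxSudakov}), and the greedy embedding of induced subgraphs due to Erd\H{o}s and Hajnal~\cite{ErdosHajnal}.

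\begin{proof}[Proof of the theorem for the torus]
Assume $d\geq0.4999$. Then $\gamma=1-2d\leq 0.0002$, $\theta=b^{-3\gamma\ell}$ and $\eta>0.08$. So the number $\sigma=\theta^{100}$ satisfies $\sigma\geq b^{-\eta\ell}$.

We have to show that a loose curve $K$ satisfies $\Phi(K)\leq\epsilon/2$. Suppose this fails at the radius $r$, and put $n=|V_r|$. Say that $u,v\in V_r$ are \emph{adjacent} if $uK$ meets $vK$. We will find an induced copy of $H$, in contradiction with Lemma~\ref{lem.sinden}.

Call \emph{configuration} a tuple of $36$ words of $V_r$, denoted by $u_i$ ($1\leq i\leq8$) and $v_{ij}$ ($1\leq i<j\leq8$), in which every $u_k$ is adjacent to every $v_{ij}$. By Jensen's inequality, applied twice, there are at least $(\epsilon/2)^{224}n^{36}$ configurations. Choose $D$ large enough in terms of $\epsilon$. Then in at least half of the configurations, the $36$ words lie in $D$-cells that are pairwise apart. The number of cells is bounded independently of $\ell$. So there are pairwise apart cells $T_i,T_{ij}$ that carry at least $c\,n^{36}$ configurations with $u_i\in T_i$ and $v_{ij}\in T_{ij}$, where $c>0$ depends only on $m$. From now on we consider only these configurations. Lemma~\ref{lem.key} has the following consequence.

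\begin{itemize}
\item[$(*)$] Let $B$ be a subset of one of the $36$ cells, with $|B|\geq\sigma n$. Then in each of the other cells, all but at most $\sigma n$ words have at least $\theta|B|$ non-neighbours in $B$.
\end{itemize}

Call $(u_1,\dots,u_8)$ \emph{poor} if, for some $i<j$, the words $u_i$ and $u_j$ have fewer than $\theta^{30}n$ common neighbours in $T_{ij}$. At most $28\,\theta^{30}n^{36}$ configurations extend a poor tuple. Given $v=(v_{ij})$, let $U_i\subset T_i$ be the set of words adjacent to all the entries of $v$. Let $N(v)$ be the number of tuples in $U_1\times\dots\times U_8$, and $N'(v)$ the number of poor ones among them. Then
$$
\sum_v\big(N(v)-\theta^{-29}N'(v)\big)\geq(c-28\,\theta)\,n^{36}\geq c\,n^{36}/2.
$$
Fix $v$ for which the summand is at least $c\,n^8/2$. Then $|U_i|\geq cn/2$ for every $i$, and the proportion of poor tuples in $U_1\times\dots\times U_8$ is at most $\theta^{29}$.

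Now choose the words $u_i\in U_i$ independently and uniformly. We claim that they are pairwise non-adjacent with probability at least $\theta^{28}/256$. Suppose that $u_1,\dots,u_{i-1}$ have been chosen, and that in each $U_j$ with $j\geq i$, a proportion at least $\theta^{i-1}$ of the words is adjacent to none of them. Call these words candidates. By $(*)$, all but at most $7\sigma n$ of the candidates in $U_i$, hence at least half of them, are non-adjacent to a proportion at least $\theta$ of the candidates in each later $U_j$. So $u_i$ is such a candidate with probability at least $\theta^{i-1}/2$. The claim follows by multiplying these bounds.

Let $Y_{ij}$ be the set of words in $T_{ij}$ that are adjacent to $u_i$ and $u_j$ and to no other $u_k$. Condition on $u_i$ and $u_j$, and suppose that they have at least $\theta^{30}n$ common neighbours in $T_{ij}$. Remove from these, successively, the neighbours of the six other words $u_k$. By $(*)$, with probability at least $1-12\sigma/c$, each of the six steps keeps a proportion at least $\theta$ of the remaining words. Therefore the probability that some $Y_{ij}$ has fewer than $\theta^{36}n$ elements is at most
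$$
\theta^{29}+28\cdot12\,\sigma/c\ <\ \theta^{28}/256.
$$
So we may fix pairwise non-adjacent words $u_1,\dots,u_8$ such that $|Y_{ij}|\geq\theta^{36}n$ for all $i<j$.

Finally we choose words $w_{ij}\in Y_{ij}$, one at a time. At each step we take a word that is non-adjacent to a proportion at least $\theta$ of each set not yet used, and we delete its neighbours from these sets. This is possible by $(*)$, because all the sets keep at least $\theta^{63}n>28\sigma n$ elements. The words $w_{ij}$ are pairwise non-adjacent, and together with the $u_i$ they induce a copy of $H$.

This proves Lemma~\ref{lem.gap}\,(ii) for the torus, and the rest of the previous section applies unchanged.
\end{proof}

\begin{proof}[Proof of the theorem for the remaining surfaces]
Let $\Gamma^+$ act on a compact connected surface $S$. If $S$ is not orientable, then each homeomorphism of $S$ has a unique orientation-preserving lift to the orientation double cover, so the action lifts to this cover. The cover is a torus only when $S$ is the Klein bottle. Thus we may assume that $S$ is orientable. If its genus is zero, we apply the planar case to its interior. The torus has just been treated.

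In all other cases, the interior of $S$ is covered by the plane, and $\pi=\pi_1(S)$ has trivial centre. Take $\ell$ so large that the automorphism group of $H_1(\pi,\bbZ/2\bbZ)$ has at most $\ell^2/2$ elements. By Corollary~\ref{cor.fibres}, the group $\Gamma^+$ acts trivially on $H_1(\pi,\bbZ/2\bbZ)$. By Paris's theorem, its image in $\mathrm{Out}(\pi)$ is residually a finite $2$-group. Since $\Gamma^+$ has no subgroup of index two, this image is trivial.

Hence every element of $\Gamma^+$ has a lift to the plane that commutes with the deck transformations. This lift is unique, because the centre of $\pi$ is trivial. The lifts therefore define an action of $\Gamma^+$ on the plane. It is trivial by the planar case, and so is the action on $S$.
\end{proof}

\end{document}
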